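\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{df}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title[Rigidity results for free Araki-Woods factors]{Rigidity results for free Araki-Woods factors with rapidly mixing or full-dimensional spectrum}
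\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a free Araki-Woods factor $\Gamma(H_\R, U_t)''$ has only one free quasi-free state, up to unitary conjugacy, whenever the spectral measure $\mu$ of $(U_t)$ expands under convolution at a logarithmic rate. If in addition $\mu$ is singular w.r.t. its higher convolution powers, every isomorphism onto another free Araki-Woods factor is a second quantization followed by an inner automorphism. The criterion allows polynomial decay of the coefficients of $(U_t)$, an absolutely continuous tensor square, and spectral measures of Hausdorff dimension one. As an application, we classify the factors associated with all Ahlfors regular measures of dimension $0<s<1$, with Salem measures, and with a large family of Riesz products.
\end{abstract}

\subjclass[2020]{46L10; 46L36; 46L54}
\keywords{Free Araki-Woods factors; Mixing representations; Deformation/rigidity; Connes' cocycle; Weak monotonicity}

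\maketitle

\section{Introduction and statement of the main results}

Shlyakhtenko \cite{Sh97} associated with every orthogonal representation $(U_t)$ of $\R$ on a separable real Hilbert space $H_\R$ the {\it free Araki-Woods} von Neumann algebra $\Gamma(H_\R, U_t)''$ and its {\it free quasi-free state} $\varphi_U$. The representation is determined by the class of a finite symmetric measure $\mu$ on $\R$, its {\it spectral measure}, together with a multiplicity function. The central problem is to decide how much of this data the factor remembers. The known answers depend on the nature of $\mu$:
\begin{enumerate}
\item If $\mu$ is atomic and not concentrated on $\{0\}$, the factor remembers exactly the group generated by the atoms \cite{Sh97}.
\item If $\mu$ has a non-zero atom, Houdayer, Shlyakhtenko \& Vaes \cite{HSV} showed that the factor remembers the measure class of $\bigvee_{n \geq 1} \mu^{\ast n}$. Isono \cite{Is} recently obtained a $q$-deformed version.
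\item If $\mu$ is continuous, one can use Connes' invariant $\tau$ \cite{Sh04} and the structure of the continuous core.
\end{enumerate}

Recall that $(U_t)$ is {\it mixing} if the Fourier transform of $\mu$ vanishes at infinity. Houdayer \cite{Ho} proved that for every mixing representation, the core is solid and $\tau$ is the usual topology. So neither property tells two mixing representations apart. Free entropy separates singular spectrum from Lebesgue spectrum \cite{Sh99, Hay, HJKN}, but we know of no published invariant that separates two mixing representations with singular spectrum. The difficulty is most visible when the coefficients of $(U_t)$ decay polynomially. In that case $\mu^{\ast n}$ is absolutely continuous for large $n$, and it may happen that the singular spectrum of the modular operator is confined to $\C\Omega \oplus H$.

We show that this small part of the Fock space is enough to recover the state. For $E \subset \R$, denote by $E^\eps$ the closed $\eps$-neighborhood of $E$.

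\begin{df}\label{expanding}
A finite symmetric measure $\mu$ on $\R$ is {\it expanding} if there exist a compact symmetric set $E$ with $\mu(E) > 0$, a sequence $\eps_j \to 0$ and an integer $n_0 \geq 1$ such that $\mu^{\ast n_0}$ is a countable sum of positive measures $\kappa$ satisfying
\begin{equation}\label{small}
\lim_{j \to \infty} \; \log(1/\eps_j) \, \sup_{y \in \R} \kappa(E^{\eps_j} + y) = 0.
\end{equation}
\end{df}

Only a piece of $\mu$ has to be thin, and only by a logarithmic factor. For instance, $\mu$ is expanding if its Fourier transform decays polynomially and it charges a compact set of lower box dimension less than $1$ (Lemma \ref{dimension}). Our main result is the following:

\begin{theo}\label{main}
Assume that the spectral measure of $(U_t)$ is expanding. Let $(K_\R, V_t)$ be any orthogonal representation of $\R$ and let $\theta : \Gamma(H_\R, U_t)'' \to \Gamma(K_\R, V_t)''$ be any $\ast$-isomorphism. Then there is a unitary $w \in \Gamma(H_\R, U_t)''$ such that $\varphi_V \circ \theta \circ \Ad(w) = \varphi_U$.

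In particular, $\bigoplus_{n \geq 1} U_t^{\otimes n}$ and $\bigoplus_{n \geq 1} V_t^{\otimes n}$ are unitarily equivalent.
\end{theo}

An orthogonal map $T : H_\R \to K_\R$ with $T U_t = V_t T$ induces a state-preserving $\ast$-isomorphism $\Gamma(T)$, its {\it second quantization}.

\begin{theo}\label{superrigid}
Assume that the spectral measure $\mu$ of $(U_t)$ is expanding and that $\mu \perp \mu^{\ast n}$ for all $n \geq 2$. Then every $\ast$-isomorphism from $\Gamma(H_\R, U_t)''$ onto a free Araki-Woods factor $\Gamma(K_\R, V_t)''$ has the form $\Gamma(T) \circ \Ad(w)$. Consequently, the two factors are isomorphic iff $(U_t) \cong (V_t)$, and $\Out(\Gamma(H_\R, U_t)'')$ is the group of orthogonal transformations of $H_\R$ commuting with $(U_t)$.
\end{theo}

The proof of Theorem \ref{main} is a deformation/rigidity argument in the sense of Popa \cite{Po}. As in \cite{HSV}, two states are compared through their Connes cocycle. There, rigidity comes from a non-amenable centralizer. Here all centralizers are amenable \cite[Corollary C]{HSV}, and rigidity comes from the linear relations that a thin spectrum forces on the vectors $U_t e$. There are three ingredients.
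\begin{enumerate}
\item A second free quasi-free state brings with it many automorphisms $\alpha$ close to the identity. We read them in the Fock space of the {\it first} state $\varphi$. If $v_t$ is the Connes cocycle between $\varphi \circ \alpha^{-1}$ and $\varphi$, then $\alpha$ sends the letter $U_t e$ approximately to the word $v_t \, (U_t e) \, v_t^*$.
\item These words satisfy the same linear relations as the $U_t e$. If the spectrum of the cocycle is spread out, the tensors $v_t \otimes U_t e \otimes v_t^*$, which remember the position of the middle letter, do not. Theorem \ref{words} shows that forgetting this position costs at most a logarithmic factor, {\it however long the words $v_t$ are}. This is the main new tool. Its proof uses the operator form of weak monotonicity of quantum entropy, due to Lin, Kim \& Hsieh \cite{LKH} (see also \cite{LSW}).
\item Popescu's Wold decomposition and Poisson kernel \cite{Pp89, Pp99}, applied to equivariant dilations, turn the resulting spectral information into a unitary conjugacy.
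\end{enumerate}

\begin{theo}\label{examples}
Theorem \ref{superrigid} applies, for every multiplicity function, to each of the following symmetric measures $\mu$:
\begin{enumerate}
\item Any compactly supported Ahlfors regular measure of dimension $0 < s < 1$.
\item Any singular measure such that $\mu \ast \mu$ is absolutely continuous and $\mu$ charges a compact set of lower box dimension less than $1$.
\item The Riesz products $\prod_{k \geq 1}(1 + a_k \cos 4^k x)$ on $[-\pi, \pi]$, where $0 \leq a_k \leq 1/2$, $a_k \to 0$ and $\limsup_K \frac{1}{\log K}\sum_{k \leq K} a_k^2 = \infty$.
\end{enumerate}
\end{theo}

Item $(1)$ contains the Bernoulli convolutions of parameter $\theta > 2$, among them the measure of Erd\"os that is the starting point of the example in \cite{Ho}. Item $(2)$ contains Salem measures of every dimension in $(1/2, 1)$. The measures in $(3)$ are mixing and have Hausdorff dimension $1$.

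We do not settle the classification problem in full. Our hypothesis leaves out singular measures that are extremely close to Lebesgue measure, and those that barely grow under convolution. Nor do we treat isomorphisms between continuous cores.

Section \ref{prelim} collects background and three lemmas. Section \ref{inequality} proves the inequality for words. Theorems \ref{main} and \ref{superrigid} are proved in Section \ref{rigidity}, and Theorem \ref{examples} in Section \ref{exsection}.

\section{Preliminary background}\label{prelim}

\subsection{Free Araki-Woods factors}

Inner products are linear in the first variable. Let $H$ be a complex Hilbert space and let $\cF = \cF(H) = \C\Omega \oplus \bigoplus_{n \geq 1} H^{\otimes n}$ be its full Fock space, with number operator $N$. A vector has {\it finite length} if it lies in a finite sum of the $H^{\otimes n}$. We write $\eta\omega$ for the concatenation of two vectors of $\cF$ and keep the symbol $\otimes$ for external tensor products. If $\eta$ has finite length, then $\ell(\eta)\omega = \eta\omega$ and $r(\eta)\omega = \omega\eta$ define bounded operators. They depend norm continuously on $\eta$ as long as its length stays bounded.

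We recall some facts from \cite{Sh97}. The representation $(H_\R, U_t)$ determines a complex Hilbert space $H \supset H_\R$. The algebra $\cM = \Gamma(H_\R, U_t)''$ is generated by the operators $\ell(\xi) + \ell(\xi)^*$, $\xi \in H_\R$, and $\varphi = \varphi_U$ is the vacuum state. Let $S = J\Delta^{1/2}$ be the Tomita operator of $\Omega$, and put $F = S^* = J\Delta^{-1/2}$ and $X = \log \Delta$. We fix the direction of time so that $\Delta^{\ri t}$ acts as $U_t^{\otimes n}$ on $H^{\otimes n}$. The maps $J$, $S$, $F$ preserve length and reverse concatenation, and $H_\R = \{e \in H : Se = e\}$.

For $e \in H$ in the domains of $S$ and $F$,
\begin{equation*}
W(e) = \ell(e) + \ell(Se)^* \in \cM \quad \text{and} \quad W_r(e) = r(e) + r(Fe)^* \in \cM'.
\end{equation*}
If $w$ is a word in such vectors, the element $W(w) \in \cM$ with $W(w)\Omega = w$ is given by the {\it Wick formula} (see \cite{HR})
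\begin{equation}\label{wick}
W(w) = \sum_{w = w'w''} \ell(w')\,\ell(Sw'')^*.
\end{equation}
These elements span a weakly dense $\ast$-subalgebra $\mathcal{A} \subset \cM$.

If $(U_t)$ has no eigenvector, then $\cM^\varphi = \C$ and $\varphi$ is the only normal state invariant under $\sigma^\varphi$. If $(U_t)$ has an eigenvector, then $\cM^\varphi$ is diffuse.

For $y \in \cM$, put $G_y = y - \sum_e r(e)\,y\,r(e)^*$, where $e$ runs over an orthonormal basis of $H$. Note that $\|G_y\| \leq 2\|y\|$.

\begin{lem}\label{hankel}
Let $y \in \cM$.
\begin{enumerate}
\item If $\eta, \zeta$ have finite length and $\zeta$ is in the domain of $F$, then $\langle G_y \zeta, \eta\rangle = \langle y\Omega, \eta\,(F\zeta)\rangle$.
\item For every $g \in C_c^\infty(\R)$, there is a constant $C_g$, independent of $y$, such that
\begin{equation*}
\|\ell(\eta)^* g(X) y\Omega\| \leq C_g\|y\| \quad \text{and} \quad \|r(\eta)^* g(X) y\Omega\| \leq C_g\|y\|
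\end{equation*}
for every $\eta$ of finite length in the unit ball of $1_{[-1,1]}(X)\cF$.
\end{enumerate}
\end{lem}

\begin{proof}
$(1)$ Let $p_\Omega$ be the projection onto $\C\Omega$. Since $r(e)$ commutes with the left creation operators, $(\ref{wick})$ gives $G_{W(w)} = \sum_{w = w'w''} \ell(w')\,p_\Omega\,\ell(Sw'')^*$. This proves the formula for $y \in \mathcal{A}$, and both sides are normal in $y$.

$(2)$ By $(1)$, we have $\|r(\eta)^* y\Omega\| \leq 2\|y\|\,\|F\eta\| \leq 4\|y\|$. Write $g(x) = \int \widehat{g}(t)e^{\ri tx}\,dt$. Then $g(X)y\Omega = y'\Omega$ with $y' = \int \widehat{g}(t)\sigma^\varphi_t(y)\,dt$, which gives the second bound. The first follows from it, because $J\ell(\eta)^*J = r(J\eta)^*$ and $Jg(X)y\Omega = \widetilde{g}(X)y^*\Omega$ with $\widetilde{g}(x) = \overline{g(-x)}e^{x/2}$.
\end{proof}

The next lemma provides the deformation. We give $\Aut(\cM)$ the $u$-topology. By \cite{Haa}, this is the topology of strong convergence of the canonical implementing unitaries.

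\begin{lem}\label{deformation}
Every free Araki-Woods algebra with its free quasi-free state $\psi$ can be realized as $(\Gamma(K_\R, V_t)'', \varphi_V)$ in such a way that the following holds. For every $0 < c < 1$, there is a sequence $(\gamma_n)$ of $\psi$-preserving automorphisms whose implementing unitaries converge weakly to $c^N$ on $\cF(K)$.
\end{lem}

\begin{proof}
The property passes to direct sums of representations. Indeed, one takes free products of the automorphisms and decomposes the Fock space into alternating tensor products.

Suppose that there are orthogonal maps $I_n$ on $K_\R$ commuting with $(V_t)$, such that $I_n^2 = -1$ and $I_n \to 0$ weakly. Then $\gamma_n = \Gamma(c + \sqrt{1 - c^2}\,I_n)$ works. If $(V_t)$ has no eigenvector, take $I_n = \ri h_n(X)$, where the $h_n$ are odd functions with values $\pm 1$ that tend to $0$ weakly in $L^2$ of the spectral measure. If $V_t = V'_t \otimes 1_{\ell^2}$, take $I_n$ acting on $\ell^2$.

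It remains to treat the almost periodic part. If it is non-trivial, we may give it infinite multiplicity without changing the algebra and the state, by the classification in \cite{Sh97}. If it is trivial, it is a sum of one-dimensional representations. For such a summand, the algebra is diffuse abelian and $c^N$ is a Markov operator \cite{VDN}. By Brown's theorem \cite{Br}, every Markov operator on a standard non-atomic probability space is a weak limit of measure-preserving automorphisms.
\end{proof}

\subsection{Relative modular operators and equivariant dilations}

Let $\varphi, \psi$ be faithful normal states, implemented by the vectors $\xi_\varphi, \xi_\psi$ of the positive cone. We use the standard relations (see \cite{Ta})
\begin{equation*}
\Delta_{\psi,\varphi}^{\ri t} = [D\psi : D\varphi]_t\,\Delta_\varphi^{\ri t}, \qquad J\Delta_{\psi,\varphi}^{\ri t}J = \Delta_{\varphi,\psi}^{\ri t}, \qquad \Delta_{\psi,\varphi}^{1/2}\,\xi_\varphi = \xi_\psi.
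\end{equation*}
The group $(\Delta_{\psi,\varphi}^{\ri t})$ implements $\sigma^\psi$ on $\cM$. It also normalizes $\cM'$ and preserves a faithful normal state on it.

\begin{lem}\label{dilation}
Let $\cM = \Gamma(H_\R, U_t)''$ and let $(\Theta_t)$ be a continuous unitary representation on $\cF(H)$ implementing $\sigma^{\varphi_U}$. There exist a separable Hilbert space $\cK \supset \cF(H)$, an extension of $(\Theta_t)$ to $\cK$ and a unital representation $\pi$ of $\mathcal{T} = C^*(\ell(H))$ on $\cK$ such that
\begin{equation*}
\Theta_t\,\pi(\ell(e))\,\Theta_t^* = \pi(\ell(U_t e)) \quad \text{and} \quad \pi(y)\zeta = y\zeta
\end{equation*}
for all $e \in H$, $y \in \mathcal{A}$ and $\zeta \in \cF(H)$.
\end{lem}

\begin{proof}
The action $\beta_t = \Ad(\Delta^{\ri t})$ on $\mathcal{T}$ is point-norm continuous. Let $\Phi(T)$ be the average of $t \mapsto \Theta_t\beta_{-t}(T)\Theta_t^*$ w.r.t. an invariant mean on $\R$. Then $\Phi$ is unital and completely positive, $\Phi \circ \beta_t = \Ad(\Theta_t) \circ \Phi$, and $\Phi(y) = y$ for $y \in \mathcal{A}$. Let $(\cK, \pi)$ be its minimal Stinespring dilation and set $\Theta_t\pi(T)\zeta = \pi(\beta_t(T))\Theta_t\zeta$. The last assertion holds because $\mathcal{A}$ lies in the multiplicative domain of $\Phi$.
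\end{proof}

\subsection{Spread representations}\label{spread}

Let $\mu$ be expanding and fix $E$, $(\eps_j)$, $n_0$ as in Definition \ref{expanding}. Denote by $\cI$ the set of finite measures that are countable sums of positive measures satisfying $(\ref{small})$. The set $\cI$ is stable under absolute continuity, under convergent sums and under convolution with any finite positive measure. Its elements have no atoms, so $\mu$ has no atoms.

Given a unitary representation of $\R$ on a separable Hilbert space $\cK$, the vectors whose spectral measure belongs to $\cI$ form a spectral subspace. We denote its orthogonal complement by $\cK_0$ and call the representation {\it spread} if $\cK_0 = 0$. We shall use three immediate facts:
\begin{itemize}
\item a bounded intertwiner $\cK \to \cK'$ maps $\cK_0$ into $\cK'_0$;
\item the tensor product of a spread representation with any representation is spread;
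\item $H^{\otimes n}$ is spread for every $n \geq n_0$.
\end{itemize}

\section{An inequality for words in the full Fock space}\label{inequality}

In this section, $H$ is an arbitrary complex Hilbert space. For an array $v = (v_{ik})$ of vectors, with $1 \leq i \leq d$ and $1 \leq k \leq m$, and for a $d \times d$ matrix $P$, we write
\begin{equation*}
|v| = \Big(\frac{1}{dm}\sum_{i,k}\|v_{ik}\|^2\Big)^{1/2} \quad \text{and} \quad (Pv)_{ik} = \sum_{i'} P_{ii'}v_{i'k}.
\end{equation*}

\begin{theo}\label{words}
There is a universal constant $C$ with the following property. For $1 \leq i \leq d$, let $\eta_i, \omega_i \in \cF$ be vectors of finite length and of norm at most $1$, let $(e_{ik})_{1 \leq k \leq m}$ be an orthonormal family in $H$, and let $z_{ik} \in \cF$. Let $R \geq 2$ and $C_0 > 0$ be such that for all $i, k$,
\begin{gather}
\sum_{i'}\|\ell(\eta_i)^*\eta_{i'}\|^2 \leq R, \qquad \sum_{i'}\|r(\omega_i)^*\omega_{i'}\|^2 \leq R, \label{flux} \\
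\|z_{ik}\| \leq C_0, \qquad \|\ell(\eta_i)^*z_{ik}\| \leq C_0, \qquad \|r(\omega_i)^*z_{ik}\| \leq C_0. \label{bounded}
\end{gather}
Put $Z_{ik} = \eta_i \otimes e_{ik} \otimes \omega_i \in \cF \otimes H \otimes \cF$. Then for every self-adjoint contraction $P \in \mathbf{M}_d(\C)$,
\begin{equation*}
\Big|\frac{1}{dm}\sum_{i,k}\langle z_{ik}, \eta_i e_{ik}\omega_i\rangle\Big| \leq C\Big(\frac{C_0}{\sqrt{m}} + \frac{C_0}{R} + \sqrt{\log R}\,\big(C_0|PZ| + |z - Pz|\big)\Big).
\end{equation*}
\end{theo}

The concatenation map is unbounded, and the point is that the lengths of $\eta_i$ and $\omega_i$ do not appear. The idea is to attach a positive operator to each way of cutting a word. This operator decreases when the cut moves to the right, and it drops sharply across most of the letters $e_{ik}$. We locate the middle letter as the place where it crosses a threshold. About $\log R$ thresholds have to be tried.

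\begin{proof}
By continuity, we may assume that all the $\eta_i, \omega_i, e_{ik}$ belong to the algebraic Fock space $\cF_a$ over a finite dimensional subspace $H_a \subset H$. Fix an orthonormal basis $\mathcal{B}$ of $H_a$. Denote by $\fc : \cF_a \otimes H_a \otimes \cF_a \to \cF_a$ the concatenation map. Its adjoint sends a word to the sum of all the ways of marking one of its letters.

{\bf Step (1) : A monotone quantity.} Define positive operators on $\cF_a$ by
\begin{align*}
\Lambda &= (\dim H_a)^{-N} + \sum_i\sum_w r(w)^*\,|\eta_i\rangle\langle\eta_i|\,r(w), \\
\Lambda' &= (\dim H_a)^{-N} + \sum_i\sum_w \ell(w)^*\,|\omega_i\rangle\langle\omega_i|\,\ell(w),
\end{align*}
where $w$ runs over all the words in $\mathcal{B}$, including the empty one. These operators are injective, and they preserve the words of length at most $n$ for every large $n$. Hence all the computations below take place in finite dimension. We have
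\begin{equation}\label{super}
\sum_{e \in \mathcal{B}} r(e)^*\Lambda r(e) \leq \Lambda \quad \text{and} \quad \sum_{e \in \mathcal{B}} \ell(e)^*\Lambda'\ell(e) \leq \Lambda'.
\end{equation}
Since $\Lambda \geq |\eta_i\rangle\langle\eta_i|$, we have $\langle\Lambda^{-1}\eta_i, \eta_i\rangle \leq 1$. By $(\ref{flux})$, we have $\langle\Lambda\eta_i, \eta_i\rangle \leq R + 1$. The same bounds hold for $\Lambda'$ and $\omega_i$.

Let $\Lambda_+$ be the compression of $\Lambda$ to $\cF_a \ominus \C\Omega = \cF_a \otimes H_a$, and let $\Lambda'_+$ be the compression of $\Lambda'$ to $\cF_a \ominus \C\Omega = H_a \otimes \cF_a$. On $\cF_a \otimes H_a \otimes \cF_a$, set
\begin{equation*}
A_- = \Lambda \otimes (\Lambda'_+)^{-1}, \qquad A_0 = \Lambda \otimes 1 \otimes (\Lambda')^{-1}, \qquad A_+ = \Lambda_+ \otimes (\Lambda')^{-1}.
\end{equation*}
Thus $A_-$ cuts the word just before the marked letter and $A_+$ just after it. The preceding bounds give
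\begin{equation}\label{moments}
\|A_0^{\pm 1/2}Z_{ik}\|^2 \leq R + 1.
\end{equation}

We have $A_+ \leq A_-$. This is the inequality of \cite{LKH}, and we recall the proof. For $e \in \mathcal{B}$, put
\begin{equation*}
Y_e\eta = \Lambda_+^{1/2}(\Lambda^{-1/2}\eta \otimes e) \quad \text{and} \quad Y'_e\omega = (\Lambda'_+)^{1/2}(e \otimes (\Lambda')^{-1/2}\omega).
\end{equation*}
By $(\ref{super})$, $\sum_e Y_e^*Y_e \leq 1$ and $\sum_e (Y'_e)^*Y'_e \leq 1$. Therefore $A_+^{1/2}A_-^{-1/2} = \sum_e Y_e \otimes (Y'_e)^*$ is the product of a row contraction and a column contraction, and so is a contraction.

{\bf Step (2) : A word crosses each threshold at most once.} Let $f(t) = t/(1+t)$. This function is operator monotone, so that for every $s \in \R$, the operator
\begin{equation*}
Q_s = f(e^{-s}A_-) - f(e^{-s}A_+)
\end{equation*}
satisfies $0 \leq Q_s \leq 1$.

\begin{claim}\label{once}
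For every $s \in \R$, the operator $\fc\,Q_s$ is a contraction.
\end{claim}

\begin{proof}[Proof of Claim \ref{once}]
Rescaling $\Lambda$, we may take $s = 0$. Let $\iota_+, \iota_- : \cF_a \otimes H_a \otimes \cF_a \to \cF_a \otimes \cF_a$ be the isometries that attach the marked letter to the first and to the second factor, respectively. For $z \in \cF_a$, the sum $\partial z \in \cF_a \otimes \cF_a$ of all the ways of cutting $z$ has two orthogonal decompositions:
\begin{equation*}
\partial z = \iota_+\fc^*z + \Omega \otimes z = \iota_-\fc^*z + z \otimes \Omega.
\end{equation*}
Put $A = \Lambda \otimes (\Lambda')^{-1}$. Then $\iota_+^*A\iota_+ = A_+$. Also $A \geq \iota_-A_-\iota_-^*$, because $B^{-1} \geq \iota(\iota^*B\iota)^{-1}\iota^*$ for any positive invertible $B$ and any isometry $\iota$. We use the variational formula
\begin{equation*}
\langle f(B)v, v\rangle = \min_{v'}\big(\|v - v'\|^2 + \langle Bv', v'\rangle\big).
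\end{equation*}
Apply it to $B = A$ and $v = \partial z$. Restricting $v'$ to the range of $\iota_+$ gives the right inequality below, and replacing $v'$ by $\iota_-^*v'$ gives the left one:
\begin{equation*}
\langle f(A_-)\fc^*z, \fc^*z\rangle \leq \langle f(A)\partial z, \partial z\rangle \leq \langle f(A_+)\fc^*z, \fc^*z\rangle + \|z\|^2.
\end{equation*}
Thus $\|Q_0^{1/2}\fc^*z\| \leq \|z\|$. Since $\|Q_0^{1/2}\| \leq 1$, the claim follows.
\end{proof}

Let $\Pi_s$ be the spectral projection of $\log A_0$ for the interval $[s - 1/2, s + 1/2]$, so that $\int \Pi_s\,ds = 1$. Define
\begin{equation*}
\cQ = \int_\R Q_s\Pi_s\,ds.
\end{equation*}
By Claim \ref{once}, $\|\fc\cQ v\| \leq \int\|\Pi_s v\|\,ds$. Split this integral at $|s| = L$ and use $\int\|\Pi_s v\|^2\,ds = \|v\|^2$ on the middle part. We get
\begin{equation*}
\|\fc\cQ v\| \leq \sqrt{2L}\,\|v\| + 3e^{-L/2}\big(\|A_0^{1/2}v\| + \|A_0^{-1/2}v\|\big).
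\end{equation*}
Take $L = 3\log R$. The matrix $P$ is a contraction for $|\cdot|$ and commutes with $A_0$. So $(\ref{moments})$ yields, for a universal constant $C'$,
\begin{equation}\label{bessel}
|\fc\cQ PZ| \leq C'\big(\sqrt{\log R}\,|PZ| + R^{-1}\big) \quad \text{and} \quad |\fc\cQ Z| \leq C'\sqrt{\log R}.
\end{equation}

{\bf Step (3) : The crossing takes place at the letter $e_{ik}$.} We have
\begin{equation*}
f(t) = \int_\R t^{p}\,d\nu(u), \quad \text{where} \quad p = \tfrac12 + \ri u \quad \text{and} \quad d\nu(u) = \frac{du}{2\cosh\pi u}.
\end{equation*}
Put $\varsigma(p) = \int_{-1/2}^{1/2}e^{sp}\,ds$. Then $\int e^{\pm sp}\,\Pi_s\,ds = \varsigma(p)A_0^{\pm p}$ and $\int|\varsigma(p)|\,d\nu(u) \leq 1$. Since $1 - f(t) = f(1/t)$, we obtain
\begin{equation*}
\cQ = 1 - \int\varsigma(p)\,A_+^{p}A_0^{-p}\,d\nu(u) - \int\varsigma(p)\,A_-^{-p}A_0^{p}\,d\nu(u).
\end{equation*}
Each of the two integrands leaves one leg of $Z_{ik}$ unchanged:
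\begin{align*}
A_+^{p}A_0^{-p}Z_{ik} &= \Lambda_+^{p}(\Lambda^{-p}\eta_i \otimes e_{ik}) \otimes \omega_i, \\
A_-^{-p}A_0^{p}Z_{ik} &= \eta_i \otimes (\Lambda'_+)^{p}(e_{ik} \otimes (\Lambda')^{-p}\omega_i).
\end{align*}
Since $\Re p = 1/2$, $(\ref{super})$ gives $\sum_k\|\Lambda_+^{p}(\Lambda^{-p}\eta_i \otimes e_{ik})\|^2 \leq 1$, and likewise for $\Lambda'$. Hence
\begin{equation*}
\cQ Z_{ik} = Z_{ik} - \vartheta_{ik} \otimes \omega_i - \eta_i \otimes \vartheta'_{ik},
\end{equation*}
with $\sum_k\|\vartheta_{ik}\|^2 \leq 1$ and $\sum_k\|\vartheta'_{ik}\|^2 \leq 1$. By $(\ref{bounded})$,
\begin{equation}\label{signal}
\frac{1}{dm}\sum_{i,k}\big|\langle z_{ik}, \fc Z_{ik} - \fc\cQ Z_{ik}\rangle\big| \leq \frac{C_0}{dm}\sum_{i,k}\big(\|\vartheta_{ik}\| + \|\vartheta'_{ik}\|\big) \leq \frac{2C_0}{\sqrt{m}}.
\end{equation}

Finally, $P$ is self-adjoint and $\fc\cQ$ does not depend on $i$. Therefore
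\begin{equation*}
\sum_{i,k}\langle z_{ik}, \fc\cQ Z_{ik}\rangle = \sum_{i,k}\langle z_{ik}, \fc\cQ(PZ)_{ik}\rangle + \sum_{i,k}\langle(z - Pz)_{ik}, \fc\cQ Z_{ik}\rangle.
\end{equation*}
The theorem follows from this identity, $(\ref{bessel})$ and $(\ref{signal})$.
\end{proof}

\section{Rigidity of the free quasi-free state}\label{rigidity}

Throughout this section, $\cM = \Gamma(H_\R, U_t)''$, $\varphi = \varphi_U$, and the spectral measure $\mu$ of $(U_t)$ is expanding. We keep the notation of Subsection \ref{spread}.

\subsection{Automorphisms close to the identity}

For $\alpha \in \Aut(\cM)$, define a probability measure $\rho_\alpha$ on $\R$ by
\begin{equation*}
\int e^{\ri tx}\,d\rho_\alpha(x) = \varphi\big([D(\varphi \circ \alpha^{-1}) : D\varphi]_t\big).
\end{equation*}

\begin{theo}\label{local}
There is a neighborhood $\mathcal{O}$ of the identity in $\Aut(\cM)$ with the following property. If $\alpha_n \in \mathcal{O}$ and $\rho_{\alpha_n}$ converges weakly to a probability measure $\rho$, then $\rho \notin \cI$.
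\end{theo}

\begin{proof}
Choose $b$ with $E \subset [-b, b]$ and put $C_1 = 1 + e^{b/2}$. The space $H_E = 1_E(X)H$ is infinite dimensional, since $\mu$ has no atoms. For $e \in H_E$, we have $\|W(e)\| \leq C_1\|e\|$ and $\|Fe\| \leq C_1\|e\|$. Fix a real function $g_0 \in C_c^\infty(\R)$ equal to $1$ on $[-b-2, b+2]$, and put $C_0 = C_1C_{g_0}$ as in Lemma \ref{hankel}. With $C$ as in Theorem \ref{words}, choose $m \geq 1$ and $0 < \delta < 1$ such that
\begin{equation}\label{constants}
23\,C_1\delta + (2C_1 + CC_0)\,m^{-1/2} < 1.
\end{equation}
Fix an orthonormal family $e_1, \dots, e_m \in H_E$. Fix also $g_1 \in C_c^\infty(\R)$ supported in $[-\delta, \delta]$, with $0 \leq g_1 \leq 1$ and $g_1(0) = 1$.

Given $\alpha \in \Aut(\cM)$, write
\begin{equation*}
\varphi' = \varphi \circ \alpha^{-1}, \qquad v_t = [D\varphi' : D\varphi]_t, \qquad \Theta_t = v_t\Delta^{\ri t}, \qquad \zeta_t = \Theta_t\Omega = v_t\Omega.
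\end{equation*}
Then $\rho_\alpha$ is the spectral measure of $\Omega$ for the representation $(\Theta_t)$.

{\bf Step (1) : Choice of the neighborhood.} We choose $\mathcal{O}$ so that every $\alpha \in \mathcal{O}$ satisfies
\begin{equation}\label{nbhd}
\max_k\|\alpha(W(e_k))\Omega - e_k\| \leq \delta \quad \text{and} \quad \sup_{t \in \R}\|g_1(X)\zeta_t - \zeta_t\| \leq \delta.
\end{equation}
The first condition clearly holds near the identity. For the second, note that
\begin{equation*}
\|\Delta^{\ri s}\zeta_t - \zeta_t\| = \|\zeta_{s+t} - v_s\zeta_t\| \leq \|\zeta_s - \Omega\| + \|(v_s - 1)\zeta_t\|.
\end{equation*}
The vector state of $\zeta_t$ is $\varphi \circ \sigma^{\varphi'}_{-t}$, which lies within $2\|\varphi - \varphi'\|$ of $\varphi$. Hence
\begin{equation*}
\sup_t\|\Delta^{\ri s}\zeta_t - \zeta_t\| \leq 2\|\zeta_s - \Omega\| + (8\|\varphi - \varphi'\|)^{1/2}.
\end{equation*}
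By the Powers-St\o rmer inequality,
\begin{equation*}
\int(e^{x/2} - 1)^2\,d\rho_\alpha(x) = \|\xi_{\varphi'} - \Omega\|^2 \leq \|\varphi - \varphi'\|.
\end{equation*}
So when $\alpha$ tends to the identity, $\rho_\alpha$ tends to the Dirac mass at $0$, and $\|\zeta_s - \Omega\| \to 0$ for every $s$. Since $g_1(X) = \int\widehat{g_1}(s)\Delta^{\ri s}\,ds$ and $\int\widehat{g_1} = 1$, we conclude by dominated convergence.

{\bf Step (2) : The image of a letter is a conjugate of that letter.} Let $\alpha \in \mathcal{O}$ and put $y_{t,k} = \alpha(W(U_te_k))$. We claim that for every $t \in \R$,
\begin{equation}\label{conjugate}
\frac{1}{m}\sum_k\big|\langle G_{y_{t,k}}\zeta_t, r(U_te_k)\zeta_t\rangle - 1\big| \leq \delta + \frac{2C_1}{\sqrt{m}}.
\end{equation}
Write $y = y_{t,k}$ and $e = U_te_k$. Since $(\Theta_t)$ implements $\alpha \circ \sigma^\varphi_t \circ \alpha^{-1}$, we have $y\zeta_t = \Theta_t\alpha(W(e_k))\Omega$. By $(\ref{nbhd})$, this vector lies within $\delta$ of
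\begin{equation*}
\Theta_te_k = v_tW_r(e)\Omega = r(e)\zeta_t + r(Fe)^*\zeta_t.
\end{equation*}
Moreover $r(e)^*G_y = r(e)^*y - y\,r(e)^*$. It follows that
\begin{equation*}
\big|\langle G_y\zeta_t, r(e)\zeta_t\rangle - 1\big| \leq \delta + \|r(Fe)^*\zeta_t\| + C_1\|r(e)^*\zeta_t\|.
\end{equation*}
The map $e \mapsto r(e)^*\zeta_t$ has Hilbert-Schmidt norm at most $1$, and $F$ has norm at most $C_1$ on $H_E$. Averaging over $k$ gives $(\ref{conjugate})$.

{\bf Step (3) : A matrix that detects $E$.} Assume by contradiction that $\alpha_n \in \mathcal{O}$ and $\rho_{\alpha_n} \to \rho \in \cI$. Choose a compactly supported Borel function $\phi : \R \to [0,1]$ such that $\rho_0 = \phi^2\rho$ satisfies $(\ref{small})$ and
\begin{equation*}
\|\phi\|_{L^2(\rho)} < 1, \qquad \|1 - \phi\|_{L^2(\rho)} \leq \delta.
\end{equation*}
Let $\mu_k$ be the spectral measure of $e_k$, let $\check{\rho}_0$ be the reflection of $\rho_0$, and put $\tau_k = \rho_0 \ast \mu_k \ast \check{\rho}_0$. Fix $h > 0$ such that the interior of $[-\pi/h, \pi/h]$ contains $E^1$ and the supports of all the $\tau_k$. From now on, implied constants do not depend on $j$.

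Let $j$ be large and put
\begin{equation*}
\eps = \eps_j, \qquad \beta_j = \sup_y\rho_0(E^{\eps} + y), \qquad d = \lceil\eps^{-9}\rceil, \qquad t_i = hi \quad (1 \leq i \leq d).
\end{equation*}
Note that $\tau_k(E^\eps) \leq \beta_j$. Choose a smooth function $\chi$ with $1_E \leq \chi \leq 1_{E^\eps}$ and $\|\chi'''\|_\infty = O(\eps^{-3})$. On $[-\pi/h, \pi/h]$, we have $\chi(x) = \sum_{l \in \Z}p_le^{\ri hlx}$ with $|p_l| = O(\eps^{-3}(1 + |l|)^{-3})$. The $d \times d$ Toeplitz matrix $P_{ii'} = p_{i'-i}$ is a self-adjoint contraction.

Let $Y$ be any self-adjoint operator and let $\xi$ be a vector of norm at most $1$ with spectral measure supported in $[-\pi/h, \pi/h]$. The $i$-th row of $P$ only misses coefficients $p_l$ with $|l| \geq \min(i, d + 1 - i)$. Hence, for $j$ large,
\begin{equation}\label{toeplitz}
\frac{1}{d}\sum_i\Big\|\sum_{i'}P_{ii'}e^{\ri t_{i'}Y}\xi - e^{\ri t_iY}\chi(Y)\xi\Big\|^2 = O(\eps^{-6}d^{-1}) \leq \eps^2.
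\end{equation}

{\bf Step (4) : The prefixes and suffixes.} In $L^2(\rho)$, let $\xi_i(x) = e^{\ri t_ix}$. Let $\Pi$ be the spectral projection of $\Sigma = \sum_i|\xi_i\rangle\langle\xi_i|$ for $[\delta^2, \infty)$. Since $|\xi_i\rangle\langle\xi_i| \leq \Sigma$, we have $\|\xi_i - \Pi\xi_i\| \leq \delta$, and so $\|\xi_i - \Pi(\phi\xi_i)\| \leq 2\delta$. Inverting $\Sigma$ on the range of $\Pi$, we can write
\begin{equation*}
\Pi(\phi\xi_i) = \sum_{i'}B_{ii'}\xi_{i'} \quad \text{with} \quad \sum_{i'}|B_{ii'}|^2 \leq \delta^{-2}.
\end{equation*}
Put $e_{ik} = U_{t_i}e_k$ and $Z^\infty_{ik} = \phi\xi_i \otimes e_{ik} \otimes \overline{\phi\xi_i}$. For fixed $k$, these vectors lie on the orbit of a vector with spectral measure $\tau_k$. So $(\ref{toeplitz})$ gives $|PZ^\infty| \leq \eps + \beta_j^{1/2}$. The same bound holds after applying $\Pi \otimes 1 \otimes \overline{\Pi}$.

Now take $\alpha = \alpha_n$ and define
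\begin{equation*}
a_i = \sum_{i'}B_{ii'}v_{t_{i'}} \in \cM, \qquad Z'_{ik} = a_i\Omega \otimes e_{ik} \otimes Ja_i\Omega.
\end{equation*}
Then $\|a_i\| \leq \sqrt{d}/\delta$. As $n \to \infty$, the Gram matrix of $(\zeta_{t_i})_i$ converges to that of $(\xi_i)_i$. We may therefore fix $n$ such that
\begin{equation*}
\|a_i\Omega\| \leq 1, \qquad \|a_i\Omega - \zeta_{t_i}\| \leq 3\delta, \qquad |PZ'| \leq 2\eps + \beta_j^{1/2}.
\end{equation*}
Let $\Phi$ be a Fej\'er mean of the unitaries $e^{\ri sN}$, $s \in [0, 2\pi]$, that moves each of the vectors $g_1(X)\zeta_{t_i}$ by at most $\delta$. Set
\begin{equation*}
\eta_i = \Phi\,g_1(X)\,a_i\Omega, \qquad \omega_i = J\eta_i, \qquad Z_{ik} = \eta_i \otimes e_{ik} \otimes \omega_i.
\end{equation*}
The vectors $\eta_i$ and $\omega_i$ have finite length and lie in the unit ball of $1_{[-\delta,\delta]}(X)\cF$. Using $(\ref{nbhd})$ and the fact that $\Phi g_1(X)$ is a contraction, we get
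\begin{equation}\label{tests}
\|\eta_i - \zeta_{t_i}\| \leq 5\delta \quad \text{and} \quad |PZ| \leq 2\eps + \beta_j^{1/2}.
\end{equation}
Since $\ell(\eta)^*e^{\ri sN} = e^{\ri sN}\ell(e^{-\ri sN}\eta)^*$, Lemma \ref{hankel} gives
\begin{equation*}
\|r(\omega_i)^*\omega_{i'}\| = \|\ell(\eta_i)^*\eta_{i'}\| \leq C_{g_1}\sqrt{d}/\delta.
\end{equation*}
So $(\ref{flux})$ holds with $R = 2 + (1 + C_{g_1}^2)d^2\delta^{-2}$. Note that $R \to \infty$ as $j \to \infty$, and that $\log R = O(\log(1/\eps))$.

{\bf Step (5) : Conclusion.} Put $z_{ik} = g_0(X)\,y_{t_i,k}\Omega$. By Lemma \ref{hankel}, $(\ref{bounded})$ holds (for its first inequality, take $\eta = \Omega$). The map $e \mapsto g_0(X)\alpha(W(e))\Omega$ is linear on $H_E$, has norm at most $C_0$ and sends $e_{ik}$ to $z_{ik}$. Since $\chi(X)e_k = e_k$, $(\ref{toeplitz})$ gives $|z - Pz| \leq C_0\eps$.

The vector $\eta_ie_{ik}\omega_i$ is fixed by $g_0(X)$, and $\omega_i = F\Delta^{1/2}\eta_i$. By Lemma \ref{hankel},
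\begin{equation*}
\langle z_{ik}, \eta_ie_{ik}\omega_i\rangle = \langle G_{y_{t_i,k}}\Delta^{1/2}\eta_i, r(e_{ik})\eta_i\rangle.
\end{equation*}
We have $\|\Delta^{1/2}\eta_i - \eta_i\| \leq \delta$. By $(\ref{tests})$, replacing both $\Delta^{1/2}\eta_i$ and $\eta_i$ by $\zeta_{t_i}$ changes the right-hand side by at most $22C_1\delta$. Combining $(\ref{conjugate})$ with Theorem \ref{words}, we obtain
\begin{equation*}
1 - 23C_1\delta - \frac{2C_1}{\sqrt{m}} \leq CC_0\Big(\frac{1}{\sqrt{m}} + \frac{1}{R} + \sqrt{\log R}\,\big(3\eps_j + \beta_j^{1/2}\big)\Big).
\end{equation*}
By $(\ref{small})$, $\beta_j\log R \to 0$ as $j \to \infty$. In the limit, this contradicts $(\ref{constants})$.
\end{proof}

\subsection{A dichotomy for relative modular operators}

\begin{prop}\label{dichotomy}
Let $\psi$ be any faithful normal state on $\cM$. If the representation $(\Delta_{\varphi,\psi}^{\ri t})$ is not spread, there is an isometry $w \in \cM$ such that
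\begin{equation*}
\sigma^\psi_t(wyw^*) = w\,\sigma^\varphi_t(y)\,w^*, \quad \forall y \in \cM, \forall t \in \R.
\end{equation*}
\end{prop}

\begin{proof}
Apply Lemma \ref{dilation} to $\Theta_t = \Delta_{\varphi,\psi}^{\ri t}$, and denote by $\mathcal{L} \subset \cK$ the original copy of $L^2(\cM)$. Let $\cW = \bigcap_{e \in H}\ker\pi(\ell(e))^*$. The Wold decomposition \cite{Pp89} reads
\begin{equation*}
\cK = (\cF \otimes \cW) \oplus \cK'.
\end{equation*}
On the first summand, $\pi(T) = T \otimes 1$ and $\Theta_t = \Delta^{\ri t} \otimes \Theta_t|_\cW$. On the second, the creation operators give an equivariant unitary $H^{\otimes n_0} \otimes \cK' \cong \cK'$, so that $\cK'$ is spread. Hence $\cK_0 \subset \cF \otimes \cW_0$.

Let $\mathbf{p}$ and $\mathbf{q}$ be the projections of $\cK$ onto $\mathcal{L}$ and onto $\cF \otimes \cW_0$. Both commute with $\pi(\mathcal{A})$ and with $(\Theta_t)$. Since $\mathcal{L}_0 \neq 0$ by assumption, $\mathbf{q}\mathbf{p}\mathbf{q} \neq 0$.

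\begin{claim}\label{degree}
Every non-zero self-adjoint operator $a$ on $\cF \otimes \cW_0$ that commutes with $\mathcal{A} \otimes 1$ and with $(\Theta_t)$ has the form $1 \otimes a_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{degree}]
Let $a_q : \cW_0 \to H^{\otimes q} \otimes \cW_0$ be the component of length $q$ of the map $\omega \mapsto a(\Omega \otimes \omega)$. It is an intertwiner, so it vanishes for $q \geq n_0$. Call {\it degree} of $a$ the largest $q$ such that $a_q \neq 0$.

Let $q$ be the degree of $a$. For a word $w$, we have $a(w \otimes \omega) = (W(w) \otimes 1)\,a(\Omega \otimes \omega)$. By $(\ref{wick})$, this vector has no component of length greater than $|w| + q$, and its component of length $|w| + q$ is $w \otimes a_q\omega$. By continuity, the same holds for every homogeneous vector $w$. Thus $a^2$ has degree at most $2q$ and $(a^2)_{2q} = (1 \otimes a_q)a_q$.

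For $w \in H^{\otimes q}$, define $a[w] \in \mathbf{B}(\cW_0)$ by $\langle a[w]\omega, \omega'\rangle = \langle a(\Omega \otimes \omega), w \otimes \omega'\rangle$. When $w$ is a word as in $(\ref{wick})$, the self-adjointness of $a$ gives $a[w]^* = a[Sw]$. Then
\begin{equation*}
(a^2)[w\,(Sw)] = a[Sw]\,a[w] = a[w]^*a[w],
\end{equation*}
which is non-zero for some $w$. So $a^2$ has degree exactly $2q$. All the powers of $a$ have degree less than $n_0$, which forces $q = 0$.
\end{proof}

By Claim \ref{degree}, $\mathbf{q}\mathbf{p}\mathbf{q} = 1 \otimes a_0$. Let $\cW_1 \neq 0$ be the support of $a_0$. The polar part of $\mathbf{p}\mathbf{q}$ is an equivariant isometry $u : \cF \otimes \cW_1 \to \mathcal{L}$ such that $u(y \otimes 1) = yu$ for all $y \in \cM$.

The map $T \mapsto u(1 \otimes T)u^*$ embeds $\mathbf{B}(\cW_1)$ equivariantly into $\cM'$. Therefore $\Ad(\Theta_t)$ preserves a non-zero normal positive functional on $\mathbf{B}(\cW_1)$. Its density has a finite dimensional eigenspace, so that $(\Theta_t)$ has a unit eigenvector $\omega \in \cW_1$. Then $w' = u(\,\cdot \otimes \omega)$ is an isometry in $\cM'$, and $\Delta_{\varphi,\psi}^{\ri t}w' = e^{\ri st}w'\Delta_\varphi^{\ri t}$ for some $s \in \R$. The isometry $w = Jw'J \in \cM$ satisfies $\Delta_{\psi,\varphi}^{\ri t}w = e^{-\ri st}w\Delta_\varphi^{\ri t}$, and the proposition follows.
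\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\psi = \varphi_V \circ \theta$ and identify $(\cM, \psi)$ with $(\Gamma(K_\R, V_t)'', \varphi_V)$. The first assertion only involves the state $\psi$, so we may assume that $(V_t)$ is as in Lemma \ref{deformation}. In this proof, $N$, $\ell$ and $\mathcal{A}$ refer to $\cF(K) = L^2(\cM)$. Let $u_t = [D\varphi : D\psi]_t$.

{\bf Step (1) : The deformation.} Let $(\gamma_n)$ be given by Lemma \ref{deformation}, with implementing unitaries $\mathbf{u}_n$. For every $\xi \in L^2(\cM)$,
\begin{equation*}
\lim_n\|\mathbf{u}_n\xi - \xi\|^2 = 2\langle(1 - c^N)\xi, \xi\rangle,
\end{equation*}
and the right-hand side tends to $0$ as $c \to 1$. So we may fix $c$ such that $\gamma_n$ belongs to the neighborhood $\mathcal{O}$ of Theorem \ref{local} for all large $n$.

The sequence $(\gamma_n)$ converges pointwise ultraweakly to the normal completely positive map $\Phi_c$ defined by $\Phi_c(y)\xi_\psi = c^Ny\xi_\psi$. Since $\gamma_n$ preserves $\psi$, we have $[D(\varphi \circ \gamma_n^{-1}) : D\varphi]_t = \gamma_n(u_t)u_t^*$. Put $\Theta_t = \Delta_{\psi,\varphi}^{\ri t}$, so that $\Theta_t\xi_\varphi = u_t^*\xi_\varphi$. Then
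\begin{equation}\label{limit}
\lim_n\int e^{\ri tx}\,d\rho_{\gamma_n}(x) = \langle\Phi_c(u_t)\Theta_t\xi_\varphi, \xi_\varphi\rangle, \quad \forall t \in \R.
\end{equation}

{\bf Step (2) : Computing the limit.} Apply Lemma \ref{dilation} to $(K_\R, V_t)$ and $(\Theta_t)$. Fix an orthonormal basis of $K$ and put $\mathbf{e} = \sum_e\pi(\ell(e))\pi(\ell(e))^*$, where $e$ runs over this basis. Consider Popescu's Poisson kernel \cite{Pp99}
\begin{equation*}
\mathbf{k} : \cK \to \cF(K) \otimes \cK, \qquad \mathbf{k}\zeta = \sum_w c^{|w|}\,w \otimes (1 - c^2\mathbf{e})^{1/2}\pi(\ell(w))^*\zeta,
\end{equation*}
where $w$ runs over the words in the basis. The sum defining $\mathbf{k}^*\mathbf{k}$ telescopes to $1$, so $\mathbf{k}$ is an isometry. It does not depend on the basis, and it satisfies
\begin{equation*}
(\ell(e)^* \otimes 1)\mathbf{k} = c\,\mathbf{k}\,\pi(\ell(e))^* \quad \text{and} \quad \mathbf{k}\Theta_t = (\Delta_\psi^{\ri t} \otimes \Theta_t)\mathbf{k}.
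\end{equation*}
By $(\ref{wick})$, $\mathbf{k}^*(y \otimes 1)\mathbf{k} = \pi(\Phi_c(y))$ for $y \in \mathcal{A}$. By normality,
\begin{equation*}
\langle\Phi_c(y)\zeta, \zeta'\rangle = \langle(y \otimes 1)\mathbf{k}\zeta, \mathbf{k}\zeta'\rangle, \quad \forall y \in \cM, \forall \zeta, \zeta' \in L^2(\cM).
\end{equation*}
Since $u_t\Delta_\psi^{\ri t} = \Delta_{\varphi,\psi}^{\ri t}$, the right-hand side of $(\ref{limit})$ equals
\begin{equation*}
\big\langle(\Delta_{\varphi,\psi}^{\ri t} \otimes \Theta_t)\mathbf{k}\xi_\varphi, \mathbf{k}\xi_\varphi\big\rangle.
\end{equation*}
By L\'evy's continuity theorem, $\rho_{\gamma_n}$ converges weakly to a spectral measure of the representation $(\Delta_{\varphi,\psi}^{\ri t} \otimes \Theta_t)$. By Theorem \ref{local}, this measure is not in $\cI$. Hence $(\Delta_{\varphi,\psi}^{\ri t})$ is not spread.

{\bf Step (3) : Conclusion.} Let $w$ be the isometry given by Proposition \ref{dichotomy} and put $p = ww^*$. Then $p \in \cM^\psi$ and $p\cM^\psi p = w\cM^\varphi w^* = \C p$. So $\cM^\psi$ is not diffuse. It follows that $(V_t)$ has no eigenvector, that $\cM^\psi = \C$, and that $w$ is a unitary. The normal state $\psi \circ \Ad(w)$ is invariant under $\sigma^\varphi$, so it equals $\varphi$.

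The last assertion follows by comparing the modular operators on the orthogonal complements of the vacuum vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{superrigid}]
By Theorem \ref{main}, it suffices to consider a $\ast$-isomorphism $\theta$ that preserves the free quasi-free states. It induces a unitary $\cF(H) \to \cF(K)$ that fixes $\Omega$ and intertwines the Tomita operators. We use it to identify the two spaces, and we normalize $\mu$ to have mass $1$.

Since $K \subset \cF(H) \ominus \C\Omega$, the spectral measure of $(V_t)$ is absolutely continuous w.r.t. $\sum_{n \geq 1}2^{-n}\mu^{\ast n}$. So the spectral measures in $\bigoplus_{n \geq 2}K^{\otimes n}$ are absolutely continuous w.r.t. $\sum_{n \geq 2}2^{-n}\mu^{\ast n}$, which is singular w.r.t. $\mu$. Therefore $H \subset K$. Passing to the vectors fixed by $S$, we get an isometry $T : H_\R \to K_\R$ intertwining $(U_t)$ and $(V_t)$. Since $\Omega$ is separating, $\theta$ sends $\ell(\xi) + \ell(\xi)^*$ to $\ell(T\xi) + \ell(T\xi)^*$ for every $\xi \in H_\R$. Since $\theta$ is onto, so is $T$, and $\theta = \Gamma(T)$.

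Finally, if an automorphism $\Gamma(T)$ equals $\Ad(w)$, then $w \in \cM^\varphi = \C$ and $T = 1$. This gives the description of $\Out(\cM)$.
\end{proof}

\section{Examples of rigid free Araki-Woods factors}\label{exsection}

\subsection{Dimension growth under convolution}

The {\it lower Hausdorff dimension} of a measure is the infimum of the Hausdorff dimensions of the sets of positive measure. We denote by $|E|$ the Lebesgue measure of $E$.

\begin{lem}\label{dimension}
Let $\mu$ be a finite symmetric measure and let $E$ be a compact set with $\mu(E) > 0$. Then $\mu$ is expanding in each of the following cases:
\begin{enumerate}
\item For some $n$, the lower Hausdorff dimension of $\mu^{\ast n}$ is larger than the lower box dimension of $E$.
\item For some $n$, $\mu^{\ast n}$ is absolutely continuous, and $\liminf_{\eps \to 0}|E^\eps|\log(1/\eps) = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
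We may replace $E$ by $E \cup (-E)$. In case $(1)$, choose $s < s'$ strictly between the two dimensions. Along a sequence $\eps_j \to 0$, the set $E^{\eps_j}$ is covered by $O(\eps_j^{-s})$ intervals of length $\eps_j$. The measure $\mu^{\ast n}$ is a countable sum of measures $\kappa$ with $\kappa(I) = O(|I|^{s'})$ for all intervals $I$, and these satisfy $(\ref{small})$. In case $(2)$, $\mu^{\ast n}$ is a countable sum of measures with bounded density.
\end{proof}

If the Fourier transform of $\mu$ decays polynomially, some convolution power of $\mu$ has a square integrable density, and only the condition on $E$ remains in case $(2)$. The measure $\mu$ itself may then have an absolutely continuous part.

\begin{proof}[Proof of Theorem \ref{examples}]
$(1)$ The support $E$ of $\mu$ has box dimension $s$. By a theorem of Dyatlov \& Zahl \cite{DZ} (see also \cite[Corollary 1.2]{RS}), the $L^2$-dimension of $\mu \ast \mu$ is larger than $s$. The $L^2$-dimension is a lower bound for the lower Hausdorff dimension, so $\mu$ is expanding by Lemma \ref{dimension}. Moreover $\mu \ast \mu$ vanishes on every translate of $E$. Hence $\mu^{\ast n}(E) = 0$ for all $n \geq 2$.

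$(2)$ This is immediate from Lemma \ref{dimension}.

$(3)$ Modulo $2\pi$, the measure $\mu^{\ast n}$ is the Riesz product with coefficients $2(a_k/2)^n$. Two Riesz products with the same frequencies are mutually singular when the difference of their coefficients is not square summable \cite{Pe}. So $\mu \perp \mu^{\ast n}$ for all $n \geq 2$.

Put $A_K = \sum_{k \leq K}a_k^2$ and $f_K(x) = \sum_{k \leq K}a_k\cos 4^kx$. W.r.t. $\mu$, the functions $\cos 4^kx$ are uncorrelated and have mean $a_k/2$. So $f_K$ has mean $A_K/2$ and variance at most $A_K$. Choose $K_j \to \infty$ such that $A_{K_j}/\log K_j \to \infty$ and $\sum_j 16/A_{K_j} < 1$. By Chebyshev's inequality, the compact symmetric set
\begin{equation*}
E = \{x \in [-\pi, \pi] : f_{K_j}(x) \geq A_{K_j}/4 \text{ for all } j\}
\end{equation*}
has positive measure. Let $K = K_j$ and $\eps_j = 4^{-K}$. Since $|f_K'| \leq 4^K$, we have $f_K \geq A_K/4 - 1$ on $E^{\eps_j}$. Consider the positive function $p(x) = \prod_{k \leq K}(1 + \frac18a_k\cos 4^kx)$. On $E^{\eps_j}$,
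\begin{equation*}
p \geq \exp(f_K/8 - A_K/64) \geq \exp(A_K/64 - 1).
\end{equation*}
On the other hand, for every $y \in \R$,
\begin{equation*}
\int p(x - y)\,d\mu^{\ast 2}(x) = \prod_{k \leq K}\Big(1 + \frac{a_k^3}{32}\cos 4^ky\Big) \leq \exp\Big(\frac{1}{32}\sum_{k \leq K}a_k^3\Big).
\end{equation*}
Since $a_k \to 0$, the last exponent is $o(A_K)$. Thus $\sup_y\mu^{\ast 2}(E^{\eps_j} + y) \leq \exp(-A_K/100)$ for $j$ large. This is $o(1/K_j)$, so $\mu \ast \mu$ satisfies $(\ref{small})$.
\end{proof}

\subsection{Three families of mixing representations}

\begin{exam}
For $\theta > 2$, let $\mu_\theta$ be the law of $\sum_{k \geq 1}\pm\theta^{-k}$, with independent fair signs. It is Ahlfors regular of dimension $\log 2/\log\theta$. By the theorems of Erd\"os and Salem \cite{Sa}, the corresponding representation is mixing exactly when $\theta$ is not a Pisot number. The associated free Araki-Woods factor remembers both $\theta$ and the multiplicity function.
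\end{exam}

\begin{exam}
For every $1/2 < s < 1$, there is a probability measure supported on a compact set of lower box dimension $s$ whose Fourier transform is $O(|t|^{-\beta})$ for all $\beta < s/2$ (see \cite{CS}). Adding its reflection, we get a symmetric singular measure whose convolution square has a square integrable density. The corresponding representation has polynomially decaying coefficients on a dense subspace, and its tensor square is absolutely continuous. The factor still determines the representation.
\end{exam}

\begin{exam}
Consider the Riesz products of Theorem \ref{examples}. By Zygmund's dichotomy \cite{Zy}, $\mu^{\ast n}$ is singular iff $\sum_k a_k^{2n} = \infty$. For $a_k = \frac12k^{-\beta}$ with $0 < \beta < 1/2$, the high convolution powers are absolutely continuous. For $a_k = 1/(2\log(k + 2))$, they are all singular, so that by \cite{Ho} the continuous core is solid and is not an amplification of a free group factor. In both cases, $\mu$ has Hausdorff dimension $1$ \cite{Pe}, and the only outer automorphisms of the factor come from the commutant of $(U_t)$.
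\end{exam}

\begin{thebibliography}{99}

\bibitem{Br} J.R. Brown, {\it Approximation theorems for Markov operators.} Pacific J. Math. {\bf 16} (1966), 13--23.

\bibitem{CS} X. Chen, A. Seeger, {\it Convolution powers of Salem measures with applications.} arXiv:1509.00460.

\bibitem{DZ} S. Dyatlov, J. Zahl, {\it Spectral gaps, additive energy, and a fractal uncertainty principle.} Geom. Funct. Anal. {\bf 26} (2016), 1011--1094.

\bibitem{Haa} U. Haagerup, {\it The standard form of von Neumann algebras.} Math. Scand. {\bf 37} (1975), 271--283.

\bibitem{Hay} B. Hayes, {\it $1$-bounded entropy and regularity problems in von Neumann algebras.} Int. Math. Res. Not. (2018), 57--137.

\bibitem{HJKN} B. Hayes, D. Jekel, S. Kunnawalkam Elayavalli, B. Nelson, {\it General solidity phenomena and anticoarse spaces for type ${\rm III_1}$ factors.} With an appendix by S. Vaes. arXiv:2409.18106.

\bibitem{Ho} C. Houdayer, {\it Structural results for free Araki-Woods factors and their continuous cores.} arXiv:0812.1325.

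\bibitem{HR} C. Houdayer, \'E. Ricard, {\it Approximation properties and absence of Cartan subalgebra for free Araki-Woods factors.} Adv. Math. {\bf 228} (2011), 764--802.

\bibitem{HSV} C. Houdayer, D. Shlyakhtenko, S. Vaes, {\it Classification of a family of non-almost-periodic free Araki-Woods factors.} J. Eur. Math. Soc. {\bf 21} (2019), 3113--3142.

\bibitem{Is} Y. Isono, {\it A boundary approach to rigidity of $q$-Araki-Woods factors.} arXiv:2610.27520.

\bibitem{LKH} T.-C. Lin, I.H. Kim, M.-H. Hsieh, {\it A new operator extension of strong subadditivity of quantum entropy.} Lett. Math. Phys. {\bf 113} (2023), 68.

\bibitem{LSW} L. van Luijk, A. Stottmeister, H. Wilming, {\it Revisiting the operator extension of strong subadditivity.} arXiv:2508.03731.

\bibitem{Pe} J. Peyri\`ere, {\it \'Etude de quelques propri\'et\'es des produits de Riesz.} Ann. Inst. Fourier {\bf 25} (1975), 127--169.

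\bibitem{Po} S. Popa, {\it On the superrigidity of malleable actions with spectral gap.} J. Amer. Math. Soc. {\bf 21} (2008), 981--1000.

\bibitem{Pp89} G. Popescu, {\it Isometric dilations for infinite sequences of noncommuting operators.} Trans. Amer. Math. Soc. {\bf 316} (1989), 523--536.

\bibitem{Pp99} G. Popescu, {\it Poisson transforms on some $C^*$-algebras generated by isometries.} J. Funct. Anal. {\bf 161} (1999), 27--61.

\bibitem{RS} E. Rossi, P. Shmerkin, {\it On measures that improve $L^q$ dimension under convolution.} arXiv:1812.05660.

\bibitem{Sa} R. Salem, {\it Algebraic numbers and Fourier analysis.} D.C. Heath, Boston, 1963.

\bibitem{Sh97} D. Shlyakhtenko, {\it Free quasi-free states.} Pacific J. Math. {\bf 177} (1997), 329--368.

\bibitem{Sh99} D. Shlyakhtenko, {\it $A$-valued semicircular systems.} J. Funct. Anal. {\bf 166} (1999), 1--47.

\bibitem{Sh04} D. Shlyakhtenko, {\it On the classification of full factors of type ${\rm III}$.} Trans. Amer. Math. Soc. {\bf 356} (2004), 4143--4159.

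\bibitem{Ta} M. Takesaki, {\it Theory of operator algebras ${\rm II}$.} Springer, Berlin, 2003.

\bibitem{VDN} D.-V. Voiculescu, K.J. Dykema, A. Nica, {\it Free random variables.} CRM Monograph Series {\bf 1}, Amer. Math. Soc., 1992.

\bibitem{Zy} A. Zygmund, {\it Trigonometric series.} Second edition, Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
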